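\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ml}{\mathcal L}
\newcommand{\Kn}{\mathrm{Kn}}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}

\title[One-dimensional inelastic gas]{Universal cooling law and hydrodynamic limit for the one-dimensional gas of inelastic particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ point particles in one dimension which move freely and collide with a restitution coefficient $r<1$. Ben-Naim, Chen, Doolen and Redner conjectured in 1999 that at large times this deterministic system behaves like the sticky gas, whatever the value of $r$. We prove this for independent initial velocities with variance $\sigma^2$ and a finite moment of order greater than four. At unit density and for $1\ll t\ll N^{3/2}$, the positions and velocities of the two gases agree in mean square on their natural scales, and the mean square velocity is asymptotic to $c\,\sigma^{4/3}t^{-2/3}$, with $c=0.4427\ldots$ independent of $r$. The result holds through inelastic collapse. We also derive the sticky solution of the pressureless Euler equations from the particle system, beyond the formation of shocks and for ill-prepared data, under the sharp condition $N(1-r)\to\infty$. The proofs rest on a weighted modulated moment which no collision can increase.
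\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of freely cooling granular gases goes back to Haff \cite{Haff}, who predicted that the energy of a homogeneous gas of inelastic particles decays like $t^{-2}$. Such a gas does not stay homogeneous. It forms dense clusters, in which infinitely many collisions can occur in finite time \cite{BM,MY92}; this is called inelastic collapse. For the late stage in one dimension, Ben-Naim, Chen, Doolen and Redner \cite{BCDR} conjectured that the degree of inelasticity is irrelevant. Every inelastic gas should have the same asymptotic statistics as the \emph{sticky gas}, in which colliding particles merge. In particular its temperature should decay like $t^{-2/3}$.

The model consists of $N\ge2$ unit masses on a circle of length $L$. We lift them to the line and keep them in order:
\[
x_i\le x_{i+1},\qquad x_{i+N}=x_i+L,\qquad v_{i+N}=v_i,\qquad i\in\Z .
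\]
The initial data are denoted by $(x_i^0,v_i^0)$, and we always assume $x_i^0<x_{i+1}^0$. The particles move freely until a gap $d_k:=x_{k+1}-x_k$ closes with relative speed $g:=v_k-v_{k+1}>0$. A \emph{collision at the bond $k$} then changes the velocities to
\begin{equation}\label{coll}
v_k'=v_k-\frac{1+r}2\,g,\qquad v_{k+1}'=v_{k+1}+\frac{1+r}2\,g,
\end{equation}
and likewise at all periodic copies of the bond. The restitution coefficient $r\in[0,1]$ may vary from one collision to another. We only require that, for given $\e\in(0,1]$ and $\delta\ge0$,
\begin{equation}\label{inel}
r\le1-\e\quad\mbox{whenever}\quad g>\delta .
\end{equation}
A constant coefficient corresponds to $\e=1-r$ and $\delta=0$. The case $\delta>0$ includes the regularization used in simulations, where slow collisions are made elastic.

The conjecture has good numerical support, but we know of no proof of it for any $r\in(0,1)$. The purpose of this work is to prove it, and to derive the pressureless Euler equations directly from \eqref{coll}.

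\subsection{Formal derivation of the cooling law}
The following heuristics are from \cite{CPY,BCDR}. Take unit density and independent velocities of variance $\sigma^2$. A cluster of $\ell$ consecutive particles has speed of order $\sigma\ell^{-1/2}$, and it meets a neighbor after travelling a distance $\ell$. Thus at time $t$ the sticky gas has
\[
\ell\approx(\sigma t)^{2/3},\qquad v^2\approx\sigma^{4/3}t^{-2/3}.
\]
In the inelastic gas, a particle entering a cluster loses its relative speed after about $1/(1-r)$ collisions, so large clusters should act as if they were sticky. The difficulty is that they do not stick exactly. They break up and emit particles, and nothing is known about the order of the collisions.

\subsection{Main results}
We use the following notation.
\begin{itemize}
\item For a sequence $c=(c_i)$ we set $\la c\ra:=\frac1N\sum_{i=1}^Nc_i$ and $\|c\|^2:=\la c^2\ra$. Products of sequences are taken termwise.
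\item $E(t):=\|v(t)\|^2$ is the mean square velocity, and $\dot d_k:=v_{k+1}-v_k$.
\item If $k<j$, then $\sum_{i=j+1}^k$ means $-\sum_{i=k+1}^j$.
\item A star refers to the sticky gas with the same initial data. In that gas, particles which meet stay together and move with their mean velocity.
\item $d_{MKR}$ is the Monge-Kantorovich-Rubinstein (first-order Wasserstein) distance.
\end{itemize}

Because of collapse, we need a notion of solution which allows collisions to accumulate.

\begin{definition}\label{def}
A pair $(x,v)$ is a \emph{motion} if there is an $N$-periodic family of nonnegative, locally finite, purely atomic measures $P_k$ on $[0,\infty)$, with no mass at $0$, such that
\begin{itemize}
\item[(i)] $d_k\ge0$, $d_kP_k=0$, and, with $Q_k(t):=P_k((0,t])$,
\[
x_i(t)=x_i^0+\int_0^tv_i(s)\,ds,\qquad v_i(t)=v_i^0+Q_{i-1}(t)-Q_i(t).
\]
\end{itemize}
It is an \emph{$(\e,\delta)$-solution} if in addition
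\begin{itemize}
\item[(ii)] for all $s>0$ and $\delta'>\delta$, the pair $(v(s-),v(s))$ is a limit of pairs $(\tilde v,\tilde v')$ such that $\tilde v'$ results from $\tilde v$ by finitely many collisions \eqref{coll} at bonds with $d_k(s)=0$, each satisfying \eqref{inel} with $\delta'$ in place of $\delta$.
\end{itemize}
\end{definition}

The measure $P_k$ records the impulses exchanged at the bond $k$. A trajectory with locally finitely many collisions obeying \eqref{inel} is a solution. Global solutions always exist, and can be obtained by the regularization of \cite{BCDR}.

\begin{proposition}\label{prop_ex}
Let $r=r(g)$ satisfy \eqref{inel} and $\sup_{g>\eta}r(g)<1$ for all $\eta>0$. In the \emph{$\eta$-cutoff dynamics}, collisions with $g\le\eta$ are made elastic, and multiple collisions are resolved into binary ones in any order. This dynamics is global for all initial data. Along a subsequence of any sequence $\eta\to0$, the positions converge locally uniformly to those of an $(\e,\delta)$-solution.
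\end{proposition}

Solutions need not be unique, and our results hold for all of them. To state the first one, let $\mathcal B$ be a standard two-sided Brownian motion and set
\[
\mathfrak m:=\E\max_{z\in\R}\Big(\mathcal B(z)-\frac{z^2}2\Big)=0.99619\ldots
\]
The numerical value is from \cite{JLM}.

\begin{theorem}\label{thm_cool}
Let $L=N$, and assume the following.
\begin{itemize}
\item[{\bf(H1)}] $v_1^0,\dots,v_N^0$ are independent with a common fixed law, which has mean zero, variance $\sigma^2>0$, and a finite moment of some order $p>4$.
\item[{\bf(H2)}] Either $x_i^0=i$, or $x_1^0,\dots,x_N^0$ are the order statistics of $N$ independent uniform points of $[0,N)$, independent of the velocities.
\end{itemize}
Set $\alpha:=\frac13-\frac1{p-1}>0$. Then every $(\e,\delta)$-solution satisfies
\begin{equation}\label{cool0}
\E\|x(t)-x^*(t)\|^2\le\frac C\e\,t^{4/3-\alpha}\log t+4\delta^2t^2,\qquad t\ge2,
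\end{equation}
where $C$ depends only on $p$ and the velocity law. Moreover, along any sequence of parameters $(N,t,\e,\delta)$ such that
\begin{equation}\label{regime}
t\to\infty,\qquad\frac{t^{2/3}}N\to0,\qquad\delta t^{1/3}\to0,\qquad\frac{\log t}{\e t^\alpha}\to0,
\end{equation}
we have
\begin{equation}\label{cool1}
t^{-4/3}\,\E\|x(t)-x^*(t)\|^2+t^{2/3}\,\E\|v(t)-v^*(t)\|^2\to0
\end{equation}
and
\begin{equation}\label{cool2}
\E\Big|t^{2/3}E(t)-\frac49\,\mathfrak m\,\sigma^{4/3}\Big|\to0 .
\end{equation}
\end{theorem}

\begin{remark}
For a constant $r<1$, condition \eqref{regime} is just $1\ll t\ll N^{3/2}$, and one may let $N\to\infty$ first. By \eqref{cool1}, the distance $d_{MKR}$ between the empirical laws of $t^{1/3}v_i$ and $t^{1/3}v_i^*$ tends to zero in mean. So the velocity distributions agree as well, as conjectured in \cite{BCDR}. All errors are bounded by measurable functions of the initial data, so the way a solution is selected plays no role.
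\end{remark}

\begin{remark}
The theorem also covers laws with $1-r(g)\ge c\min\{1,g^\nu\}$ and $0<\nu<3\alpha$: take $\delta=t^{-1/3}/\log t$ and $\e=c\delta^\nu$. For Gaussian velocities this allows every $\nu<1$, including the viscoelastic exponent $\nu=1/5$.
\end{remark}

\begin{remark}
For $\e\to0$ it is further predicted in \cite{BCDR} that the sticky regime begins at $t\approx\e^{-3/2}$. We do not prove this. For Gaussian velocities our result applies from $t=\e^{-3-\theta}$ on, for any $\theta>0$.
\end{remark}

Our argument has parallels with the work of Choi and Yun \cite{CY} on a Paveri-Fontana traffic model. Three features of that work have analogues here. The interaction keeps the velocity support from spreading. The dissipation of a first-order velocity moment pays for the quadratic collision term. And a moment modulated by a smooth pressureless flow controls a Wasserstein distance to that flow; see also \cite{FK}.

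The limit in \cite{CY} holds while the Euler solution is smooth, whereas here shocks appear at once. We therefore do not modulate by the limiting flow. For each point $(t,y)$ we use the smooth pressureless flow which focuses there,
\[
\bar u(s,x)=\frac{y-x}{t-s},\qquad s<t,
\]
and we consider the relative velocities $w_i=(t-s)(\bar u(s,x_i)-v_i)$, which are constant in free flight. We weight their first moment by the exponential of their partial sums. The loss of relative speed in a collision compensates for the change of weight, so the weighted moment cannot increase. Comparing its values at times $0$ and $t$ shows that the inelastic gas obeys the variational formula of the sticky gas up to a logarithmic error.

The same estimate gives the hydrodynamic limit to the pressureless Euler equations
\begin{equation}\label{euler}
\pa_t\rho+\pa_x(\rho u)=0,\qquad\pa_t(\rho u)+\pa_x(\rho u^2)=0 .
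\end{equation}
The relevant solution is the sticky one of \cite{ERS,BG}. We use its description by Natile and Savar\'e.

\begin{proposition}[{\cite[Sections 2 and 3]{NS}}]\label{prop_ns}
Let $\rho_0$ be a compactly supported probability measure on $\R$ with quantile function $X_0$. Let $u_0\in L^\infty(\rho_0)$ and $V_0:=u_0\circ X_0$. Let $X(t)$ be the derivative of the convex envelope of $m\mapsto\int_0^m(X_0+tV_0)$ on $[0,1]$, and let $\rho(t)$ be the image of Lebesgue measure under $X(t)$. Then $X$ is Lipschitz in $t$ with values in $L^2(0,1)$, and $\pa_tX=u(t,X)$ for a.e.\ $t$, where $(\rho,u)$ is a distributional solution of \eqref{euler} with data $(\rho_0,u_0)$. If $\rho_0$ has finite support, this is the sticky particle dynamics.
\end{proposition}

In the next theorem $L$ is so large that the particles do not feel the periodicity. It is thus a statement about the gas on the line. We write $f^N:=\frac1N\sum_{i=1}^N\delta_{(x_i,v_i)}$ for the empirical measure and $\rho^N$ for its spatial marginal.

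\begin{theorem}\label{thm_hydro}
Let $T\ge1$, $L=2T+5$, and $|x_i^0|,|v_i^0|\le1$ for $1\le i\le N$. Set
\[
\Kn:=\frac1{N\e},\qquad\TV:=\sum_{i=1}^{N-1}|v_{i+1}^0-v_i^0|,\qquad\mu:=\Kn\log\big(2+\min\{\TV,\Kn^{-1}\}\big)+\delta^2 .
\]
\begin{itemize}
\item[(i)] Every $(\e,\delta)$-solution satisfies, with $C=C(T)$,
\[
\sup_{0\le t\le T}\|x(t)-x^*(t)\|^2\le C\mu,\qquad\int_0^T\|v(t)-v^*(t)\|^2\,dt\le C\mu^{1/3}.
\]
\item[(ii)] Suppose that $\Kn\to0$, $\delta\to0$, and $f^N(0)\rightharpoonup f_0$, where the spatial marginal $\rho_0$ of $f_0$ has no atoms. Let $u_0$ be the local mean velocity of $f_0$, and let $(\rho,u)$ be given by Proposition \ref{prop_ns}. Then
\[
\sup_{0\le t\le T}d_{MKR}(\rho^N(t),\rho(t))+\int_0^Td_{MKR}\big(f^N(t),\rho(t)\otimes\delta_{u(t)}\big)\,dt\to0 .
\]
\item[(iii)] For all $N\ge2$ and $\e\le1/2$ there are data with $\TV\le4$ for which the solutions of Proposition \ref{prop_ex} with $r\equiv1-\e$ satisfy
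\[
\|x(1)-x^*(1)\|^2\ge\frac1{16}\min\{1,\Kn\}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The measure $f_0$ need not be monokinetic. The quantity $\|x-x^*\|$ is the second-order Wasserstein distance between the two empirical densities. By (iii), its rate $\sqrt{\Kn}$ for velocities of bounded variation is optimal, and the condition $\Kn\to0$ cannot be dropped.
\end{remark}

Let us place these results in the literature. For the sticky gas itself, the exponent $2/3$ was found in \cite{CPY}. Rigorous bounds were given in \cite{MP}, and the scaling limit and its relation to the Burgers equation were worked out in \cite{Fra,FMP}. The hydrodynamic limit of sticky particles is the subject of \cite{ERS,BG,NS}.

For $0<r<1$, the mathematical work on the particle system has mostly concerned collapse; see \cite{BC,CD} and the references there. Simulations of the late stage can be found in \cite{BCDR,BBRTW,SDR}. In \cite{SDR}, departures from the sticky gas are observed from $t\approx\delta^{-1}$ on. Theorem \ref{thm_cool} shows that they do not affect the leading order in \eqref{cool1}--\eqref{cool2} as long as $t\ll\delta^{-3}$. The regime in which $\Kn$ stays of order one leads formally to a kinetic equation \cite{MY93,BCP}.

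The closest rigorous result is due to Jabin and Rey \cite{JR}. They start from the one-dimensional inelastic Boltzmann equation, which presupposes molecular chaos, and show by compactness that its limits solve \eqref{euler} and satisfy the Oleinik condition. They identify the limit with the sticky solution for well-prepared data.

Our functional has several relatives. Position-ordered interaction functionals appear in \cite{Bony,JR}, and weighted relative entropies in \cite{KV}. Replacing a maximum by a sum of exponentials is familiar from Hopf \cite{Hopf}.

The plan is the following. Section \ref{sec_pre} contains a support estimate and some exact identities. Section \ref{sec_ex} constructs global solutions. In Section \ref{sec_comp} we prove the deterministic comparison with the sticky gas. Theorems \ref{thm_cool} and \ref{thm_hydro} are deduced from it in Sections \ref{sec_cool} and \ref{sec_hydro}.

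\section{Preliminaries: Support estimate and energy identities}\label{sec_pre}

We call a function of locally bounded variation a \emph{jump function} if its derivative is purely atomic. Let $h$ be a vector-valued jump function and let $\Theta$ be locally Lipschitz. Locally, $|D\Theta(h)|\le C|Dh|$ and $|D\Theta(s,h(s))|\le C(ds+|Dh|)$. Hence $\Theta(h)$ is a jump function, and $\Theta(s,h(s))$ is the sum of a locally Lipschitz function and a jump function.

The first lemma is a local form of the non-spreading of the velocity support.

\begin{lemma}\label{lem_supp}
For an $(\e,\delta)$-solution, $E$ and $\max_i|v_i|$ are nonincreasing. For $t>0$ and $y\in\R$, so is
\[
b(s):=\max_{i\in\Z}\big((2t-s)|v_i(s)|-|x_i(s)-y|\big),\qquad0\le s\le t .
\]
\end{lemma}

\begin{proof}
A collision involves two particles at the same position. It replaces their velocities by convex combinations of them, and it lowers $v_k^2+v_{k+1}^2$ by $(1-r^2)g^2/2$. By Definition \ref{def}(ii), none of the three quantities has a positive jump. This settles the first two, which are jump functions.

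Only finitely many indices matter in $b$. For a.e.\ $s$, each function under the maximum has derivative at most $-|v_i|+|v_i|=0$, so $b'\le0$ a.e. Since $b$ is the sum of a Lipschitz function and a jump function, it is nonincreasing.
\end{proof}

For $N$-periodic sequences $q$ and $c$ we will often use
\begin{equation}\label{sbp}
\la(q_{i-1}-q_i)c_i\ra=\la q_i(c_{i+1}-c_i)\ra .
\end{equation}

The sticky gas is a motion. Indeed, when a group of particles merges, the incoming velocities are nonincreasing in the index. The impulses are the partial sums of their deviations from the mean, and are therefore nonnegative. Since a closed gap never reopens,
\begin{equation}\label{stick}
Q_k^*(s)\,d_k^*(\tau)=Q_k^*(s)\,\dot d_k^*(\tau)=0\qquad\mbox{for }s\le\tau .
\end{equation}

For any motion we define
\[
\Pi_k(t):=\int_0^tQ_k(s)\,ds,\qquad M(t,y):=\max\{i:x_i(t)\le y\},
\]
and
\[
U(t,y):=\max_{k\in\Z}\Big(\sum_{i=1}^k(y-x_i^0-tv_i^0)+\Pi_k(t)\Big).
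\]
The expression under the maximum has increments $y-x_k(t)$. So the maximum is attained at $k=M(t,y)$, and $\pa_yU=M$ a.e. We also need the function
\[
W(t,y):=\max_{k\in\Z}\Big(\sum_{i=M(0,y)+1}^k(y-x_i^0-tv_i^0)+\Pi_k(t)\Big),
\]
which is $L$-periodic in $y$. The difference $U-W$ depends only on the initial data, so $U-U^*=W-W^*$ is periodic.

For the sticky gas, the gap with index $k=M^*(t,y)$ is open, so $\Pi_k^*(t)=0$ for this $k$. As $\Pi^*\ge0$, we recover the variational formula of \cite{ERS,BG}:
\begin{equation}\label{lax}
U^*(t,y)=\max_{k\in\Z}\sum_{i=1}^k(y-x_i^0-tv_i^0).
\end{equation}
In the same way, $\Pi^*$ can be omitted from the definition of $W^*$.

\begin{lemma}\label{lem_vir}
Every motion satisfies
\[
\frac1N\int_0^LW(t,y)\,dy=\int_0^t(t-s)E(s)\,ds .
\]
\end{lemma}

\begin{proof}
We have $W(0,\cdot)=0$, and $W$ is locally Lipschitz in $t$, uniformly in $y$. If $y$ is not one of the points $x_i(t)$, the right derivative in $t$ is
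\[
\pa_tW=Q_{M(t,y)}(t)+\sum_{i\in\Z}v_i^0\big(\mathbf 1_{\{x_i^0\le y\}}-\mathbf 1_{\{x_i(t)\le y\}}\big).
\]
Hence $\frac d{dt}\frac1N\int_0^LW\,dy=\la Qd\ra+\la v^0(x-x^0)\ra$. Since $d_kP_k=0$, the derivative of the right side is $\la Q\dot d\ra+\la v^0v\ra$. By \eqref{sbp}, $\la Q\dot d\ra=\la(v-v^0)v\ra$. Therefore
\begin{equation}\label{vir}
\la Qd\ra+\la v^0(x-x^0)\ra=\int_0^tE(s)\,ds,
\end{equation}
and one more integration gives the claim.
\end{proof}

We measure the deviation from the sticky gas by the integrated excess of energy,
\[
G(t):=\int_0^t(t-s)\big(E(s)-E^*(s)\big)\,ds .
\]

\begin{lemma}\label{lem_G}
Every motion satisfies
\[
G(t)=\frac1N\int_0^L(U-U^*)(t,y)\,dy=\frac12\|x(t)-x^*(t)\|^2+\la\Pi(t)\,d^*(t)\ra .
\]
\end{lemma}

\begin{proof}
The first equality follows from Lemma \ref{lem_vir}. For the second, note that
\[
v_i^0=v_i^*-(Q_{i-1}^*-Q_i^*),\qquad x_i-x_i^*=(\Pi-\Pi^*)_{i-1}-(\Pi-\Pi^*)_i .
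\]
Thus \eqref{vir}, \eqref{sbp} and \eqref{stick} give
\[
G'=\la Qd\ra+\la v^0(x-x^*)\ra=\la Qd\ra+\la\Pi\dot d^*\ra-\la Q^*d\ra .
\]
On the other hand,
\[
\frac d{dt}\Big(\frac12\|x-x^*\|^2+\la\Pi d^*\ra\Big)=\la(Q-Q^*)(d-d^*)\ra+\la Qd^*\ra+\la\Pi\dot d^*\ra .
\]
The two derivatives agree because $Q^*d^*=0$, and both functions vanish at $t=0$.
\end{proof}

\section{Global-in-time existence: Proof of Proposition \ref{prop_ex}}\label{sec_ex}

\subsection{The cutoff dynamics}
Each collision with $g>\eta$ lowers the energy by at least a fixed amount, so there are finitely many of them. Between them all collisions are elastic, and the gas is a free gas up to relabeling. A free gas has finitely many crossing times in a bounded interval. At each such time, every exchange lowers the number of inversions among the velocities of a group of coincident particles, so finitely many exchanges occur. Hence the dynamics is global.

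\subsection{Removal of the cutoff}
All speeds are bounded by $V:=1+\max_i|v_i^0|$. At any time some gap is at least $L/N$, and it stays open for a further time $L/(4NV)$. During this time the corresponding $Q_k^\eta$ is constant, so by the formula for $v_i$ every $Q_j^\eta$ increases by at most $2NV$. Thus $Q^\eta$ is locally bounded, uniformly in $\eta$. It also vanishes on a fixed neighborhood of $t=0$.

By Helly's theorem, along a subsequence $Q^\eta\to Q$ at the continuity points of a right-continuous limit $Q$. Then $x^\eta\to x$ locally uniformly, and Definition \ref{def}(i) passes to the limit.

To check (ii), let $s\pm h$ be continuity points of $Q$. If $h$ is small and then $\eta$ is small, all collisions in $(s-h,s+h]$ occur at bonds with $d_k(s)=0$. For $\eta<\delta'$, the pair $(v^\eta(s-h),v^\eta(s+h))$ is then of the required kind. We let $\eta\to0$ and then $h\to0$.

\subsection{The impulses are atomic}
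Let $P_k^c$ be the non-atomic part of $P_k$, and let $q_k$ be its density with respect to $P^c:=\sum_{j=1}^NP_j^c$. The measure $P_k^c$ is carried by times at which $v$ is continuous and $d_k=0$. At such a time $d_k$ is differentiable and minimal, so $\dot d_k=0$.

The non-atomic part of the derivative of a $BV$ function vanishes on each level set of the function \cite[Propositions 3.73 and 3.92]{AFP}. Applied to $\dot d_k$, this gives
\[
q_k(2q_k-q_{k-1}-q_{k+1})=0\qquad P^c\mbox{-a.e.}
\]
Summing over $k$, we get $\sum_{k=1}^N(q_k-q_{k-1})^2=0$. At each time some gap is open, so for $P^c$-a.e.\ time one of the $q_k$ vanishes, and hence all do. Therefore $P^c=0$. \qed

\section{Comparison with the sticky gas}\label{sec_comp}

For $t>0$ and $y\in\R$ we introduce three quantities which depend only on the initial data:
\begin{align*}
a(t,y)&:=\max_{i\in\Z}\big(2t|v_i^0|-|x_i^0-y|\big)_+,\\
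n(t,y)&:=\#\{i\in\Z:|x_i^0-y|\le a(t,y)\},\\
K(t,y)&:=\#\{i\in\Z:x_i^0+tv_i^0<y\le x_{i+1}^0+tv_{i+1}^0\}.
\end{align*}
They are $L$-periodic in $y$. Moreover $K\ge1$, and
\begin{equation}\label{intK}
\int_0^LK(t,y)\,dy=\sum_{i=1}^N\big(d_i^0+t(v_{i+1}^0-v_i^0)\big)_+\le L+t\sum_{i=1}^N(v_{i+1}^0-v_i^0)_+ .
\end{equation}
The central estimate of the paper is the following.

\begin{proposition}\label{prop_main}
Let $\Lambda:=\min\{K,1+2\e n\}$. Every $(\e,\delta)$-solution satisfies, for all $t>0$,
\[
G(t)\le\frac1{N\e}\int_0^La(t,y)\log\big(2\Lambda(t,y)\big)\,dy+2\delta^2t^2 .
\]
\end{proposition}

\subsection{A weighted modulated moment}
Fix $t>0$, $y\in\R$, $\delta'>\delta$ and $a'>a:=a(t,y)$, and set
\[
\beta:=t\delta',\qquad\kappa:=\e/a'.
\]
For $0\le s\le t$ define
\[
S_k(s):=\sum_{i=1}^k(y-x_i^0-tv_i^0)+\int_{(0,s]}(t-\tau)\,P_k(d\tau).
\]
By Definition \ref{def}(i), the increments of this sequence are the modulated velocities:
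\[
w_k(s):=S_k(s)-S_{k-1}(s)=y-x_k(s)-(t-s)v_k(s).
\]
Our functional is
\[
\ml[S]:=\sum_{k\in\Z}e^{\kappa\beta k}\big(e^{\kappa S_k}-e^{\kappa S_{k-1}}\big)_+ .
\]
The series converges, since $S_k(s)\le C-ck^2$ for some $c,C>0$.

\begin{lemma}\label{lem_mono}
The function $s\mapsto\ml[S(s)]$ is nonincreasing on $[0,t]$.
\end{lemma}

\begin{proof}
It is a locally Lipschitz function of the $N$ jump functions $\int_{(0,s]}(t-\tau)P_k(d\tau)$. So it is a jump function, and it suffices to examine its jumps. There is no jump at $s=t$, so let $s<t$.

\smallskip
\emph{Step 1: a single collision.} Consider a collision at the bond $k$ which obeys \eqref{inel} with $\delta'$. Suppose that the incoming velocities satisfy
\begin{equation}\label{cone}
(2t-s)|v_i|\le a'+|x_i(s)-y|\qquad\mbox{for all }i .
\end{equation}
Put $\gamma:=w_{k+1}-w_k=(t-s)g>0$. The collision raises $S_k$ by $(1+r)\gamma/2$ and does not change $S_{k\pm1}$. The new increments are
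\[
w_k'=w_{k+1}-\frac{1-r}2\gamma,\qquad w_{k+1}'=w_k+\frac{1-r}2\gamma,
\]
and both lie in $[w_k,w_{k+1}]$. Write $F_j:=e^{\kappa S_j}$. The two terms of $\ml$ which contain $S_k$ add up to $e^{\kappa\beta k}J(F_k)$, where
\[
J(F):=(F-F_{k-1})_++e^{\kappa\beta}(F_{k+1}-F)_+ .
\]
We claim that $J(F_k')\le J(F_k)$.

The function $J$ is nonincreasing for $F\le\max\{F_{k-1},F_{k+1}\}$, and $F_k'>F_k$. So we may assume $F_k'>\max\{F_{k-1},F_{k+1}\}$. Then
\[
w_k\le w_{k+1}'<0<w_k'\le w_{k+1}.
\]
By the convexity of the exponential and the inequality $1-z\le e^{-z}$,
\begin{equation}\label{ratio}
\begin{aligned}
\frac{J(F_k')}{J(F_k)}&=e^{\kappa(|w_k|-\beta)}\,\frac{e^{\kappa w_k'}-1}{e^{\kappa w_{k+1}}-1}\le e^{\kappa(|w_k|-\beta)}\,\frac{w_k'}{w_{k+1}}\\
&\le\exp\Big(\kappa(|w_k|-\beta)-\frac{(1-r)\gamma}{2w_{k+1}}\Big).
\end{aligned}
\end{equation}
If $g\le\delta'$, then $|w_k|\le\gamma\le\beta$, and the claim follows.

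If $g>\delta'$, then $1-r\ge\e$. Let $m:=(t-s)\max\{|v_k|,|v_{k+1}|\}$. Since $x_k=x_{k+1}$ and $w_k,w_{k+1}$ have opposite signs, we have $|x_k-y|\le m$. Since $2(t-s)\le2t-s$, condition \eqref{cone} gives $2m\le a'+m$. Thus $\gamma\le2m\le2a'$. As $|w_k|+w_{k+1}=\gamma$,
\[
\kappa|w_k|\,w_{k+1}\le\frac{\kappa\gamma^2}4\le\frac{\e\gamma}2\le\frac{(1-r)\gamma}2 .
\]
So the exponent in \eqref{ratio} is nonpositive, and the claim is proved.

The argument applies to every periodic copy of the bond, and different copies affect different terms of $\ml$. Hence the collision does not increase $\ml$. It also preserves \eqref{cone}.

\smallskip
\emph{Step 2: a general jump.} Let $(\tilde v,\tilde v')$ approximate $(v(s-),v(s))$ as in Definition \ref{def}(ii). Lemma \ref{lem_supp} gives $b(s-)\le a<a'$, so $\tilde v$ satisfies \eqref{cone} once it is close enough to $v(s-)$.

Let $q_k$ be the total impulse at the bond $k$ in the chain of collisions leading from $\tilde v$ to $\tilde v'$. Then $\tilde v_i'-\tilde v_i=q_{i-1}-q_i$, and $q$ vanishes at the open bonds, of which there is at least one. Hence $q_k\to P_k(\{s\})$.

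Let $\tilde S$ be the sequence with $\tilde S_0=S_0(s-)$ and increments $y-x_i(s)-(t-s)\tilde v_i$. By Step 1, $\ml[\tilde S+(t-s)q]\le\ml[\tilde S]$. Dominated convergence gives $\ml[S(s)]\le\ml[S(s-)]$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_main}}
Set $Z_k:=e^{\kappa(S_k+\beta k)}$. Then
\begin{equation}\label{Z}
\ml[S]=\sum_kZ_k\big(1-e^{-\kappa w_k}\big)_+,\qquad Z_k-Z_{k-1}=Z_k\big(1-e^{-\kappa(w_k+\beta)}\big).
\end{equation}

\emph{Lower bound at $s=t$.} Let $j:=M(t,y-\beta)$. For $k\le j$ we have $w_k=y-x_k(t)\ge\beta$, and so
\[
Z_k-Z_{k-1}\le Z_k(1-e^{-2\kappa w_k})\le2Z_k(1-e^{-\kappa w_k}).
\]
We sum over $k\le j$ and use $\int_{(0,t]}(t-\tau)P_j(d\tau)=\Pi_j(t)$ to obtain
\[
2\ml[S(t)]\ge Z_j=\exp\Big(\kappa\big(U(t,y-\beta)+2\beta M(t,y-\beta)\big)\Big).
\]

\emph{Upper bound at $s=0$.} By \eqref{lax}, $Z_k\le\bar Z:=\exp(\kappa U^*(t,y+\beta))$ for all $k$. Only indices with $w_k>0$ contribute to $\ml$, and by \eqref{Z} each contributes at most $Z_k-Z_{k-1}$. These indices form exactly $K$ maximal blocks of consecutive integers. The sum over each block telescopes, so $\ml[S(0)]\le K\bar Z$.

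For a second bound, recall that $2t|v_k^0|\le a+|x_k^0-y|$. If $|x_k^0-y|>a$, then $w_k$ has the sign of $y-x_k^0$. By telescoping, all such indices together contribute at most $\bar Z$. Each of the other $n$ indices has $|w_k|\le2a$, and contributes at most $2\kappa a\bar Z\le2\e\bar Z$. Altogether,
\[
\ml[S(0)]\le\Lambda\bar Z .
\]

\emph{Conclusion.} We apply Lemma \ref{lem_mono}, take logarithms, and let $a'\downarrow a$:
\[
U(t,y-\beta)+2\beta M(t,y-\beta)\le U^*(t,y+\beta)+\frac a\e\log(2\Lambda).
\]
The function $D:=(U-U^*)(t,\cdot)$ is periodic and Lipschitz, with $D'=M-M^*$ a.e. For a.e.\ $y$, the last inequality reads
\[
D(y-\beta)+2\beta D'(y-\beta)\le\frac a\e\log(2\Lambda)+\int_0^{2\beta}\big(M^*(t,y-\beta+h)-M^*(t,y-\beta)\big)\,dh .
\]
We integrate over one period in $y$. The term with $D'$ disappears. Since $M^*(t,y+L)=M^*(t,y)+N$, the last term gives $\int_0^{2\beta}Nh\,dh=2N\beta^2$. It remains to use Lemma \ref{lem_G} and to let $\delta'\downarrow\delta$. \qed

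\subsection{Relative entropy estimate}
The function $G$ also controls the modulated kinetic energy, except near times at which the sticky gas loses much energy.

\begin{lemma}\label{lem_rel}
Every $(\e,\delta)$-solution satisfies, for $0<2h\le t$,
\[
\|v(t)-v^*(t)\|^2\le4\big(E^*(t-2h)-E^*(t+2h)\big)+\frac4{h^2}\big(G(t-2h)+G(t)+G(t+h)\big).
\]
\end{lemma}

\begin{proof}
For $\tau\ge t$, \eqref{sbp} and \eqref{stick} give
\begin{equation}\label{rel}
\|v(t)-v^*(\tau)\|^2=E(t)-E^*(\tau)-2\la Q(t)\dot d^*(\tau)\ra .
\end{equation}
This identity holds for any motion. For the sticky gas it becomes
\begin{equation}\label{rel*}
\|v^*(t)-v^*(\tau)\|^2=E^*(t)-E^*(\tau).
\end{equation}

We average \eqref{rel} over $\tau\in[t+h,t+2h]$. Since $d^*\ge0$ and $0\le hQ(t)\le\Pi(t+h)$, Lemma \ref{lem_G} shows that the last term contributes at most
\[
\frac2h\la Q(t)d^*(t+h)\ra\le\frac2{h^2}G(t+h).
\]
Next, $E$ and $E^*$ are nonincreasing, $G''=E-E^*$, and $G\ge0$. Hence
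\[
h^2\big(E(t)-E^*(t-2h)\big)\le G(t)-2G(t-h)+G(t-2h)\le G(t)+G(t-2h).
\]
So for some $\tau\in[t+h,t+2h]$,
\[
\|v(t)-v^*(\tau)\|^2\le E^*(t-2h)-E^*(t+2h)+\frac{G(t-2h)+G(t)+2G(t+h)}{h^2}.
\]
Combining this with \eqref{rel*} and the triangle inequality proves the lemma.
\end{proof}

\section{Universal cooling law: Proof of Theorem \ref{thm_cool}}\label{sec_cool}

In this section, constants depend only on $p$ and the velocity law.

\subsection{Estimate of the error}
Let $\bar{\mathbb P}$ and $\bar\E$ refer to the initial data together with an independent uniform point $y\in[0,N]$. A union bound and Markov's inequality give
\[
\bar{\mathbb P}(a>\lambda)\le(2t)^p\,\E|v_1^0|^p\int_\R\frac{dz}{(\lambda+|z|)^p}\le Ct^p\lambda^{1-p}.
\]
Since $p-1>2$, it follows that $\bar\E a^2\le Ct^{2p/(p-1)}$.

By \eqref{intK}, $\bar\E K\le1+2\sigma t$. The function $z\mapsto\log^2(e+z)$ is concave on $[0,\infty)$, so $\bar\E\log^2(2K)\le C\log^2t$ for $t\ge2$. Since $p/(p-1)=4/3-\alpha$, Proposition \ref{prop_main} and the Cauchy-Schwarz inequality yield
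\begin{equation}\label{EG}
\E G(t)\le\frac C\e\,t^{4/3-\alpha}\log t+2\delta^2t^2,\qquad t\ge2 .
\end{equation}
By Lemma \ref{lem_G}, this proves \eqref{cool0} and the part of \eqref{cool1} concerning positions.

\subsection{Energy of the sticky gas}
The relation between the sticky gas and Brownian motion with parabolic drift is well known \cite{Fra,FMP}. We give a proof of the form that we need.

\begin{lemma}\label{lem_sticky}
If $t\to\infty$ and $t^{2/3}/N\to0$, then $t^{2/3}E^*(t)\to\frac49\mathfrak m\sigma^{4/3}$ in $L^1$.
\end{lemma}

\begin{proof}
Set $\ell:=(\sigma t)^{2/3}$ and $\Phi(t):=\int_0^t(t-s)E^*(s)\,ds$. We first show that
\begin{equation}\label{Phi}
\ell^{-2}\Phi(t)\to\mathfrak m\quad\mbox{in }L^1 .
\end{equation}

\emph{Step 1: moment bounds.} Fix $y$ and put $j:=M(0,y)$. By \eqref{lax},
\[
W^*(t,y)=\max_{k\in\Z}(tA_k-B_k),\qquad A_k:=-\sum_{i=j+1}^{j+k}v_i^0,\qquad B_k:=\sum_{i=j+1}^{j+k}(x_i^0-y).
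\]
The law of the velocities is invariant under cyclic shifts, so $A$ is independent of the positions. We have $A_{k+N}=A_k+A_N$, and $\E A_k^4\le Ck^2$ for $|k|\le N$. Hence Doob's inequality gives
\begin{equation}\label{momA}
\E\max_{|k|\le2m}A_k^4\le C\big(m^2+m^4N^{-2}\big),\qquad m\ge1 .
\end{equation}

For $k\ge1$ we have $B_{\pm k}=\xi_1+\dots+\xi_k$, where $\xi_i$ is the distance from $y$ to the $i$-th particle on the corresponding side. On the lattice, $i-1\le\xi_i\le i$. For uniform positions, $\xi_i/N$ has the Beta law with parameters $(i,N+1-i)$ when $i\le N$, and $\xi_{i+N}=\xi_i+N$. In both cases
\[
\E|\xi_i-i|\le C\sqrt i\quad(i\le N),\qquad\E\,\xi_i^{-3}\le Ci^{-3}\quad(i\ge4).
\]
Since $B_{\pm m}\ge\frac m2\xi_{\lceil m/2\rceil}$, we get
\begin{equation}\label{momB}
\E\max_{|k|\le m}\Big|B_k-\frac{k^2}2\Big|\le Cm^{3/2}\quad(m\le N),\qquad\E B_{\pm m}^{-3}\le Cm^{-6}\quad(m\ge8).
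\end{equation}

\emph{Step 2: truncation.} Fix $R\ge1$ and let $m_0:=\lceil R\ell\rceil$. We may assume $8\le m_0\le N/2$. The maximum of $tA_k-B_k$ over $|k|\le m_0$ is nonnegative, and $B_{\pm k}$ increases with $k\ge0$. So restricting the maximum to $|k|\le m_0$ lowers $W^*$ by at most
\[
\sum_{m=m_0,2m_0,4m_0,\dots}\ \sum_\pm\Big(t\max_{|k|\le2m}|A_k|-B_{\pm m}\Big)_+ .
\]
We use $(z-c)_+\le z^4/c^3$ for $z\ge0$, $c>0$, together with \eqref{momA} and \eqref{momB}. The expectation of the sum is then at most
\[
Ct^4\big(m_0^{-4}+m_0^{-2}N^{-2}\big)\le C\ell^2R^{-2}.
\]
Now define
\[
Y_j:=\max_{|k|\le m_0}\Big(-t\sum_{i=j+1}^{j+k}v_i^0-\frac{k^2}2\Big),\qquad j\in\Z .
\]
The set of $y$ with $M(0,y)=j$ has length $d_j^0$. Averaging over $y$ and using Lemma \ref{lem_vir} and \eqref{momB}, we find
\begin{equation}\label{trunc}
\E\big|\Phi(t)-\la d^0Y\ra\big|\le C\ell^2R^{-2}+Cm_0^{3/2}.
\end{equation}

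\emph{Step 3: averaging.} Since $\sigma t=\ell^{3/2}$, Donsker's theorem shows that $\ell^{-2}Y_0$ converges in law to $\max_{|z|\le R}(\mathcal B(z)-z^2/2)$. By Doob's inequality, $\E Y_0^2\le CR\ell^4$, so the means converge too.

The variables $Y_j$ are identically distributed, and two of them are independent if their indices are at cyclic distance at least $2m_0$. Also $\la d^0\ra=1$. Hence, given the positions, $\la d^0Y\ra$ has mean $\E Y_0$ and variance at most
\[
\frac{4m_0}N\,\|d^0\|^2\,\E Y_0^2 .
\]
We have $\E\|d^0\|^2\le2$ and $m_0/N\to0$. Therefore $\ell^{-2}\la d^0Y\ra$ tends in $L^1$ to the constant $\E\max_{|z|\le R}(\mathcal B(z)-z^2/2)$. We combine this with \eqref{trunc} and let $R\to\infty$ to obtain \eqref{Phi}.

\smallskip
\emph{Step 4: differentiation.} Let $h=\theta t$ with $\theta\in(0,1/4)$ fixed. Since $\Phi''=E^*$ is nonincreasing,
\[
\frac{\Phi(t+2h)-2\Phi(t+h)+\Phi(t)}{h^2}\le E^*(t)\le\frac{\Phi(t)-2\Phi(t-h)+\Phi(t-2h)}{h^2}.
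\]
By \eqref{Phi}, $t^{-4/3}\Phi(\lambda t)\to\mathfrak m(\sigma\lambda)^{4/3}$ in $L^1$ for each $\lambda>0$. After multiplication by $t^{2/3}$, both bounds thus converge in $L^1$ to constants. As $\theta\to0$, these constants tend to the second derivative of $\mathfrak m(\sigma\lambda)^{4/3}$ at $\lambda=1$, which is $\frac49\mathfrak m\sigma^{4/3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_cool}}
Under \eqref{regime}, estimate \eqref{EG} gives $\E G(\lambda t)=o(t^{4/3})$ for each fixed $\lambda>0$. We apply Lemma \ref{lem_rel} with $h=\theta t$ and use Lemma \ref{lem_sticky}:
\[
\limsup\,t^{2/3}\,\E\|v(t)-v^*(t)\|^2\le\frac{16}9\,\mathfrak m\,\sigma^{4/3}\big((1-2\theta)^{-2/3}-(1+2\theta)^{-2/3}\big).
\]
Letting $\theta\to0$ completes the proof of \eqref{cool1}. Finally,
\[
|E-E^*|\le\|v-v^*\|^2+2\|v-v^*\|\sqrt{E^*},
\]
so $t^{2/3}\E|E(t)-E^*(t)|\to0$. Together with Lemma \ref{lem_sticky}, this gives \eqref{cool2}. \qed

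\section{Hydrodynamic limit: Proof of Theorem \ref{thm_hydro}}\label{sec_hydro}

All speeds are at most $1$, so the bond $N$ stays open on $[0,T+1]$. On this interval $\sum_{i=1}^Nx_i\,Dv_i=\sum_{k=1}^{N-1}d_kP_k=0$, and therefore
\begin{equation}\label{line}
\|x(t)\|^2=\|x^0\|^2+2t\la x^0v^0\ra+2\int_0^t(t-s)E(s)\,ds .
\end{equation}

\subsection{Error estimates}
For $t\le T+1$ we have $a\le2t<L$, and hence $n\le2N$. By \eqref{intK}, the mean of $K$ over a period is at most $1+\TV$. Proposition \ref{prop_main} and Jensen's inequality give
\begin{equation}\label{Gmu}
G(t)\le\frac{2tL}{N\e}\log\big(2+2\min\{\TV,4N\e\}\big)+2\delta^2t^2\le C\mu .
\end{equation}
The estimate of the positions now follows from Lemma \ref{lem_G}.

For the velocities we may assume $\mu\le1/8$, since $\|v-v^*\|^2\le4$. Let $h:=\mu^{1/3}$. We use the trivial bound on $[0,2h]$ and Lemma \ref{lem_rel} on $[2h,T]$. Since $0\le E^*\le1$, we have $\int_{2h}^T(E^*(t-2h)-E^*(t+2h))\,dt\le4h$. Thus
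\[
\int_0^T\|v-v^*\|^2\,dt\le24h+C\mu h^{-2}\le C\mu^{1/3}.
\]
This proves (i).

\subsection{Identification of the limit}
Let $X^N$, $V^N$ and $X^{*N}$ be the step functions on $(0,1]$ equal to $x_i$, $v_i$ and $x_i^*$ on $(\frac{i-1}N,\frac iN]$. The quantile functions $X^N(0)$ converge to $X_0$ a.e. Since $\rho_0$ has no atoms, for a.e.\ $m$ we have
\[
\int_0^mV^N(0)=\int_{\{x\le X^N(0,m)\}}v\,df^N(0)+O(1/N)\to\int_{\{x\le X_0(m)\}}v\,df_0=\int_0^mV_0 .
\]
Thus the primitives of $X^N(0)+tV^N(0)$, which are uniformly Lipschitz, converge uniformly to the primitive of $X_0+tV_0$. Their convex envelopes then converge uniformly, and the derivatives of the envelopes converge a.e.\ and boundedly. By Proposition \ref{prop_ns}, $X^{*N}(t)\to X(t)$ in $L^2(0,1)$.

Since $\mu\to0$, Lemma \ref{lem_G} and \eqref{Gmu} give $X^N(t)\to X(t)$ in $L^2(0,1)$. The convergence is uniform on $[0,T+1]$, because these curves are $1$-Lipschitz. It follows that $V^N=\pa_tX^N\rightharpoonup\pa_tX$ weakly in $L^2((0,T+1)\times(0,1))$.

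Testing \eqref{euler} with $x^2$ and $x$ shows that $(X,\pa_tX)$ also satisfies \eqref{line}. The initial terms in \eqref{line} converge, and so does its left side. Hence
\[
\int_0^{T+1}(T+1-s)\|V^N(s)\|_{L^2}^2\,ds\to\int_0^{T+1}(T+1-s)\|\pa_tX(s)\|_{L^2}^2\,ds .
\]
Weak convergence and convergence of these weighted norms imply that $V^N\to\pa_tX=u(t,X)$ strongly in $L^2((0,T)\times(0,1))$. Finally,
\[
d_{MKR}(\rho^N,\rho)\le\|X^N-X\|_{L^2},\qquad d_{MKR}(f^N,\rho\otimes\delta_u)\le\|X^N-X\|_{L^2}+\|V^N-\pa_tX\|_{L^2},
\]
which proves (ii).

\subsection{Optimality}
Let $m:=\min\{\lfloor N/2\rfloor,\lfloor1/(2\e)\rfloor\}$, so that $m\e\le1/2$ and $m\ge\frac N4\min\{1,\Kn\}$. Place $2m$ equally spaced particles symmetrically in $[-\frac1{16},\frac1{16}]$. Give the left half velocity $1$ and the right half velocity $-1$. Place the other particles, equally spaced, in $[\frac12,1]$ with velocity $1$. Then $\TV\le4$. The particles of the second group take part in no collision before time $1$, and we ignore them. In the sticky gas, the first $2m$ particles are all at the origin at time $1$.

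We claim that the $\eta$-cutoff dynamics has the following property at all times up to $1$. Exactly $m$ particles move in each direction, and each has speed at least $1-j\e$, where $j\le m$ is the number of oppositely moving particles behind it in the order of the indices.

This holds initially. Two colliding particles which move in the same direction have the same $j$, and their new velocities are convex combinations of the old ones. In a head-on collision $g\le2$, so $v_{k+1}'\ge v_k-\e$ and $v_k'\le v_{k+1}+\e$. The two directions are exchanged, and the number $j$ attached to each of them increases by one. It is unchanged for all other particles. This proves the claim.

In particular all speeds are at least $1/2$. Identity \eqref{line} for these $2m$ particles gives
\[
\sum_{i=1}^{2m}x_i(1)^2\ge-\frac{4m}{16}+\frac{2m}4=\frac m4 .
\]
This bound persists as $\eta\to0$. Hence $\|x(1)-x^*(1)\|^2\ge m/(4N)\ge\frac1{16}\min\{1,\Kn\}$, which is (iii). \qed

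\end{document}
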